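# Lossless decoupling and sharp bilinear Strichartz estimates on waveguides and tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp bilinear Strichartz estimate, with no $\varepsilon$-loss, on every flat $\mathbb R^m\times\mathbb T^n$ of dimension at least three other than a three-dimensional torus. On the square three-torus the estimate is false. This settles the case $m=1$, $n\ge2$ left open by Deng, Fan, Yang, Zhao and Zheng, and removes the loss in the torus estimate of Fan, Staffilani, Wang and Wilson in dimensions $d\ge4$. For $m=1$, $n\ge4$ we also find the sharp dependence on the time interval. The main tool is that $\ell^2$ decoupling for the paraboloid holds without $\varepsilon$-loss above the critical exponent, in every dimension.

## 1. Introduction

Let $X=\mathbb R^m\times(\mathbb R^n/\Gamma)$ and $d=m+n\ge3$, where $\Gamma$ is a lattice whose nonzero vectors have length at least $\lambda$. The *square* case is $\Gamma=\lambda\mathbb Z^n$, that is, $X=\mathbb R^m\times\mathbb T^n_\lambda$. Suppose that
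$$\operatorname{supp}\hat f\subset\{|\xi|\ge N_1\},\qquad \operatorname{supp}\hat g\subset\{|\xi|\le N_2\},\qquad N_1>0,\quad N_2\ge 1/\lambda. \tag{1}$$
After changing $N_1,N_2$ by constant factors, this includes Littlewood–Paley pieces $P_{N_1}f$, $P_{N_2}g$. We study the estimate
$$\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2(X\times[0,T])}^2\le C\,K\,\|f\|_2^2\|g\|_2^2,\qquad K=\frac{N_2^{d-3}}{\lambda}+\frac{N_2^{d-1}}{N_1}. \tag{2}$$

### Previous results

- Deng, Fan, Yang, Zhao and Zheng [4] proved (2) for $m\ge2$ with $T=\infty$, and a two-dimensional analogue on $\mathbb R\times\mathbb T_\lambda$. They left $m=1$, $n\ge2$ open.
- Fan, Staffilani, Wang and Wilson [5] proved (2) on rectangular tori, for $T=1\le\lambda$, with an extra factor $N_2^\varepsilon$. They suggested that this factor might be removable for $d\ge3$. Wang [14] gave a simpler proof with the same loss. Zhao and Zheng [15] obtained the waveguide version, also with this loss.
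- For $\lambda=1$, the scale-invariant bounds of Herr, Tataru and Tzvetkov [10] and Killip and Vişan [11] have $N_2^{d-2}(N_2/N_1+1/N_2)^\delta$ in place of $K$, for some $\delta>0$. Estimate (2) corresponds to $\delta=1$. Hani [7] treated the semiclassical range $\lambda\ge N_1$.
- Deng, Di, Ma, Yan and Yang [3] found the long-time linear $L^4$ constant on $\mathbb R\times\mathbb T^n$ up to a factor $N^\varepsilon$.

### New results

**Theorem 1.** *Let $d\ge3$ and $(m,n)\ne(0,3)$. Under (1), estimate (2) holds with $T=\lambda^2$ and a constant depending only on $d$.*

*In the square case with $n\ge1$ and $N_1\ge N_2$, the factor $K$ is optimal. On the square torus $\mathbb T^3$, estimate (2) is false.*

The new cases are $m=1$, $n\ge2$ and $m=0$, $n\ge4$. The lattice need not be rational or rectangular. For $m=1$ no global estimate holds [4], and the next theorem quantifies this.

**Theorem 2.** *Let $m=1$, $n\ge4$ and $T\ge\lambda^2$. Under (1),*
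$$\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2(X\times[0,T])}^2\le C_d\Big(1+\frac{T^{1/2}}{\lambda^2N_2}\Big)K\,\|f\|_2^2\|g\|_2^2 .$$
*In the square case with $N_1\ge N_2$, this is optimal for every such $T$.*

The main tool is a Euclidean inequality. Fix $k\ge1$ and $a\ge1$, and put $q=2(k+2)/k$. For $N\ge1$, call a family $(F_j)_{j\in\mathbb Z^k,\,|j|\le N}$ of functions on $\mathbb R^k\times\mathbb R$ *admissible* if
$$\operatorname{supp}\hat F_j\subset\{(\xi,\omega):|\xi-j|\le a,\ |\omega-|\xi|^2|\le a\}.$$

**Theorem 3.** *For $q<p<\infty$ and every admissible family,*
$$\Big\|\sum_jF_j\Big\|_p\le C_{k,p,a}\,N^{\frac k2-\frac{k+2}p}\Big(\sum_j\|F_j\|_p^2\Big)^{1/2}.$$

Bourgain and Demeter [2] proved this with an extra factor $N^\varepsilon$. For the parabola, a logarithmic bound is in [6] and constant loss is the subject of the recent preprint [16], so no novelty is claimed for $k=1$. We know of no earlier proof for $k\ge2$. Our applications use $k\ge3$ and $p=4$.

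We do not determine the optimal bilinear constant on $\mathbb T^3$, or the optimal long-time constant for $m=1$, $n=2,3$.

**Sources of ideas.** Removing an $\varepsilon$ through a Stein–Tomas argument on large values goes back to Bourgain [1]; see also [11]. Those arguments use Weyl sums. We use a density bound instead, in the spirit of Heo, Nazarov and Seeger [8]. The reduction to slabs follows [10], and lower-dimensional decoupling on slabs is used in [5, 14]. Sections 4 and 5 build on the measure estimates of [13, 4, 3].

**Notation.** We write $e(s)=e^{2\pi is}$. A *majorant* of a bounded set is a nonnegative Schwartz function that is at least $1$ on the set and has Fourier support in the ball of radius $1/2$ about the origin.

## 2. Proof of Theorem 3

Write $F=\sum_jF_j$ and $S_p=(\sum_j\|F_j\|_p^2)^{1/2}$. Constants may depend on $k$, $a$ and the exponents. We use two published results.

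**Bourgain–Demeter [2].** For admissible families and every $\varepsilon>0$,
$$\|F\|_q\lesssim_\varepsilon N^\varepsilon S_q. \tag{3}$$
This is the usual statement after parabolic rescaling and splitting into $O(1)$ separated subfamilies.

**Strichartz [12].** Uniformly in $\tau\in\mathbb R$,
$$\int_{\mathbb R^k}|\hat G(\xi,|\xi|^2+\tau)|^2\,d\xi\lesssim\|G\|_{q'}^2. \tag{4}$$

The Galilean maps $(\xi,\omega)\mapsto(\xi-\xi_0,\ \omega-2\xi_0\cdot\xi+|\xi_0|^2)$ preserve $\omega-|\xi|^2$ and induce isometries of every $L^p$.

Fix a real $\Theta\in C_c^\infty(\mathbb R^{k+1})$ equal to $1$ on $\{|\xi|\le a+\sqrt k,\ |\tau|\le a\}$. For $L\ge1$ and $\sigma\in\mathbb R^k$ define
$$\hat\phi_{\sigma,L}(\xi,\omega)=\Theta\Big(\frac{\xi-\sigma}L,\frac{\omega-|\xi|^2}{L^2}\Big).$$
A change of variables gives
$$|\phi_{\sigma,L}(x,t)|=L^{k+2}\,|\phi_{0,1}(L(x+2t\sigma),L^2t)|. \tag{5}$$
In particular $\|\phi_{\sigma,L}\|_1\lesssim1$.

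If $S_\infty\le1$, then $|F|\lesssim N^{k/2}$. The key point is that, for values within a factor $Q$ of this bound, the loss $N^\varepsilon$ can be replaced by $Q^\varepsilon$.

**Proposition 4.** *If $S_\infty\le1$ and $Q\ge2$, then for every $\varepsilon>0$,*
$$N^{k+2}\,\big|\{|F|>N^{k/2}/Q\}\big|\lesssim_\varepsilon Q^{q+\varepsilon}S_q^q .$$

*Proof.* We may assume $S_q<\infty$. Let $c_0\in(0,1)$ be a small constant, fixed in Step 2, and set
$$r_0=c_0Q^{-4/k},\qquad L=\lceil Q^{10}/c_0\rceil .$$
If $N<L^3$, the claim follows from (3) and Chebyshev's inequality, because $kq/2=k+2$. So assume $N\ge L^3$. Then $N^{-1}\le L^{-2}\le r_0$.

Let $E$ be any bounded measurable subset of the level set, and put
$$h=N^{k+2}\,1_E\,F/|F|,\qquad d\nu=|h|\,dx\,dt.$$
We must bound the total mass $\|\nu\|$. For $z_0=(x_0,t_0)$ let $B_r(z_0)=\{|x-x_0|\le Nr,\ |t-t_0|\le r\}$, and define
$$A=\sup_{z_0}\ \sup_{1/N\le r\le r_0}\frac{\nu(B_r(z_0))}{(Nr)^k}<\infty .$$

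**Step 1: a kernel estimate.** Fix a large constant $C_0$, a nonnegative $\chi\in C_c^\infty(\mathbb R^k)$ equal to $1$ on $\{|\xi|\le C_0\}$, and a majorant $\psi$ of $[-C_0,C_0]$. For $1/N\le r\le r_0$ consider the positive semidefinite form
$$\mathcal E_r(G,H)=\int\hat G\,\overline{\hat H}\,\Psi_r,\qquad \Psi_r(\xi,\omega)=\chi(\xi/N)\,\psi\big(r(\omega-|\xi|^2)\big).$$
Write $\mathcal E_r(G)=\mathcal E_r(G,G)$. By (4),
$$\mathcal E_r(G)\lesssim r^{-1}\|G\|_{q'}^2. \tag{6}$$
The convolution kernel of this form is $r^{-1}N^k\mathcal K_r$, where
$$\mathcal K_r(x,t)=\check\psi(t/r)\int\chi(\xi)\,e(Nx\cdot\xi+N^2t|\xi|^2)\,d\xi .$$
Put $|(x,t)|_N=N|x|+N^2|t|$. The last integral is $O((1+N^2|t|)^{-k/2})$. By integration by parts, it decays faster than any power of $N|x|$ once $N|x|\gg1+N^2|t|$. Hence
$$|\mathcal K_r(x,t)|\lesssim 1_{|t|\le r}\,\big(1+|(x,t)|_N\big)^{-k/2}\Big(1+\frac{|x|}{1+N|t|}\Big)^{-k-1}.$$

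We claim that, for all $z=(x,t)$ and $R\ge1$,
$$\int_{|z-z'|_N\ge R}|\mathcal K_r(z-z')|\,d\nu(z')\lesssim A\,(R^{-k/2}+r^{k/2}). \tag{7}$$
For $1/N\le s\le r$, covering by boxes $B_s$ gives
$$\int_{|t-t'|\le s}\Big(1+\frac{|x-x'|}{Ns}\Big)^{-k-1}d\nu(z')\lesssim A(Ns)^k .$$
So the region $|t-t'|\le1/N$ contributes $O(AR^{-k/2})$ to (7). For $s=2^{-i}r\ge1/N$, the region $s/2<|t-t'|\le s$ contributes
$$\lesssim (N^2s)^{-k/2}A(Ns)^k=As^{k/2}.$$
Summing over $i\ge0$ proves (7).

Since $|h|\le N^{k+2}$, the complementary region $|z-z'|_N<R$ contributes $O(R^{k+1})$.

**Step 2: the density is bounded independently of $N$.** Let $B=B_r(z_0)$ with $1/N\le r\le r_0$. Take a majorant $w$ of $\{|x|\le1,|t|\le1\}$, and put
$$w_B(x,t)=w\Big(\frac{x-x_0}{Nr},\frac{t-t_0}r\Big).$$
Multiplication by $w_B$ moves $\xi$ by at most $1/(Nr)\le1$ and $\omega$ by at most $1/r$. Therefore $F_jw_B$ has Fourier support in $\{|\xi-j|\le a+1,\ |\omega-|\xi|^2|\lesssim1/r\}$.

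These sets have bounded overlap, and $\Psi_r\ge1$ on them if $C_0$ is large. Thus
$$\|Fw_B\|_2^2\lesssim\sum_j\|F_jw_B\|_2^2\lesssim(Nr)^kr,$$
and, by Plancherel and Cauchy–Schwarz,
$$N^{k/2}Q^{-1}\nu(B)\le\int Fw_B\,\overline{h1_B}\le\|Fw_B\|_2\,\mathcal E_r(h1_B)^{1/2}.$$
Step 1 with $R=1/r_0$ gives
$$\mathcal E_r(h1_B)\lesssim r^{-1}N^k\,\nu(B)\,\big(r_0^{-k-1}+Ar_0^{k/2}\big).$$
Combining these inequalities and taking the supremum over $B$, we obtain
$$A\le C_1Q^2\big(r_0^{-k-1}+Ar_0^{k/2}\big)=C_1Q^2r_0^{-k-1}+C_1c_0^{k/2}A,$$
with $C_1$ independent of $c_0$. Choose $c_0$ so that $C_1c_0^{k/2}\le1/2$. Since $A$ is finite,
$$A\lesssim Q^{2+4(k+1)/k}\le Q^{10}\le L. \tag{8}$$

**Step 3: a dual estimate for caps of size $L$.** Let $\sigma$ range over the points of $L\mathbb Z^k$ for which $\sigma+[0,L)^k$ meets $\{|\xi|\le N\}$. There are $O((N/L)^k)$ of them. Write $\phi_\sigma=\phi_{\sigma,L}$ and $\mathcal E=\mathcal E_{L^{-2}}$. The supports of the $\hat\phi_\sigma$ have bounded overlap, and $\Psi_{L^{-2}}\ge1$ on them. Define
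$$[G]_p=\Big(\sum_\sigma\|G*\phi_\sigma\|_p^2\Big)^{1/2}.$$
We shall prove
$$[h]_{q'}\lesssim(\log Q)\,N^{k/2}\|\nu\|^{1/q'}. \tag{9}$$

Partition $\mathbb R^{k+1}$ into a grid of cells $\beta$ with spatial side $1/L$ and time side $1/(NL)$. Put $h_\beta=h1_\beta$ and $\nu_\beta=\nu(\beta)$. Each cell is covered by $O(1)$ boxes $B_{1/N}$, so
$$\nu_\beta\lesssim A,\qquad\|h_\beta\|_{q'}=N^{k/2}\nu_\beta^{1/q'}.$$
Each cell satisfies
$$\mathcal E(h_\beta)\lesssim L^2N^k\nu_\beta^{2/q'},\qquad [h_\beta]_1\lesssim(N/L)^{k/2}\nu_\beta^{1/q'}. \tag{10}$$

The first bound follows from (6). For the second, translate so that $0\in\beta$, and set $y=(L(x+2t\sigma),L^2t)$. Cauchy–Schwarz gives
$$\|h_\beta*\phi_\sigma\|_1\lesssim L^{-(k+2)/2}\sum_{|\alpha|\le k+1}\|y^\alpha(h_\beta*\phi_\sigma)\|_2.$$
Since $y$ is linear in $(x,t)$,
$$y^\alpha(h_\beta*\phi_\sigma)=\sum_{\gamma\le\alpha}\binom\alpha\gamma(y^\gamma h_\beta)*(y^{\alpha-\gamma}\phi_\sigma).$$
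By (5), $y^{\alpha-\gamma}\phi_\sigma$ has $L^1$ norm $O(1)$. Its Fourier support lies in $\operatorname{supp}\hat\phi_\sigma$.

Because $|\sigma|\lesssim N$ and $L\le N$, each $y^\gamma$ is a combination, with bounded coefficients, of the monomials $P$ of degree at most $k+1$ in $(Lx,NLt)$. These monomials do not depend on $\sigma$ and are $O(1)$ on $\beta$. By Plancherel, bounded overlap and (6),
$$[h_\beta]_1\lesssim L^{-(k+2)/2}\sum_P\mathcal E(Ph_\beta)^{1/2}\lesssim L^{-k/2}\|h_\beta\|_{q'}.$$
This proves (10).

Now sort the cells into classes indexed by dyadic $D\ge1$. The class $D=1$ consists of the cells with $\nu_\beta\le1$. For $D\ge2$, the class $D$ consists of those with $D/2<\nu_\beta\le D$. By (8) there are $O(\log Q)$ nonempty classes.

Fix a class. Let $H$ be the sum of its functions $h_\beta$, and $V$ the sum of its masses $\nu_\beta$. Then
$$[H]_1\lesssim(N/L)^{k/2}\,VD^{-1/q}. \tag{11}$$
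For $D\ge2$ this follows from (10), and for $D=1$ from Young's inequality.

Next, $[H]_2^2\lesssim\mathcal E(H)=\sum_{\beta,\beta'}\mathcal E(h_\beta,h_{\beta'})$. By Cauchy–Schwarz and (10), the pairs of cells whose closures meet contribute
$$\lesssim L^2N^k\sum_\beta\nu_\beta^{2/q'}\le L^2N^k\,VD^{1-2/q}.$$
For every other pair we have $|z-z'|_N\ge N/L\ge L^2$ on $\beta\times\beta'$. By (7) and (8), these pairs contribute $\lesssim L^2N^kV\cdot AL^{-k}\lesssim L^2N^kV$. Hence
$$[H]_2^2\lesssim L^2N^k\,VD^{1-2/q}. \tag{12}$$

Hölder's inequality gives $[H]_{q'}\le[H]_1^{1-2/q}[H]_2^{2/q}$. Insert (11) and (12). The powers of $D$ cancel, and so do the powers of $L$, because $(k+2)/q=k/2$. Thus $[H]_{q'}\lesssim N^{k/2}V^{1/q'}$. Summing over the classes proves (9).

**Step 4: conclusion.** Let $F^\sigma=\sum_{j\in\sigma+[0,L)^k}F_j$, so that $F^\sigma=F^\sigma*\phi_\sigma$. Then
$$N^{k/2}Q^{-1}\|\nu\|\le\langle F,h\rangle=\sum_\sigma\langle F^\sigma,h*\phi_\sigma\rangle\le\Big(\sum_\sigma\|F^\sigma\|_q^2\Big)^{1/2}[h]_{q'} .$$
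After a Galilean map, (3) applies to each $F^\sigma$ at scale $O(L)$. So the first factor on the right is $\lesssim_\varepsilon L^\varepsilon S_q$. With (9) this gives
$$\|\nu\|^{1/q}\lesssim_\varepsilon Q\,L^\varepsilon(\log Q)\,S_q .$$
Since $L\lesssim Q^{10}$, the proposition follows. ∎

*Proof of Theorem 3.* Fix $p_0\in(q,p)$. If $S_\infty\le1$, apply Proposition 4 with $\varepsilon<p_0-q$ and sum over dyadic $Q\ge2$. This gives $\|F\|_{p_0}^{p_0}\lesssim N^{kp_0/2-k-2}S_q^q$. By homogeneity,
$$\|F\|_s\lesssim N^{\frac k2-\frac{k+2}s}S_q^{q/s}S_\infty^{1-q/s},\qquad s\in\{p_0,\infty\}, \tag{13}$$
where the case $s=\infty$ is Cauchy–Schwarz. It remains to interpolate.

Suppose $S_p<\infty$, and let $F_j^*$ be the decreasing rearrangement of $|F_j|$. For $i\in\mathbb Z$ put
$$\Omega_{j,i}=\{F_j^*(2^{i+1})<|F_j|\le F_j^*(2^i)\},\qquad H_i=\sum_j(F_j1_{\Omega_{j,i}})*\phi_{j,1},$$
and $b_i=2^{i/p}\big(\sum_jF_j^*(2^i)^2\big)^{1/2}$. Then $|\Omega_{j,i}|\le2^{i+1}$ and $F=\sum_iH_i$ in $L^p$. Since $p\ge2$, Minkowski's inequality gives $\|b\|_{\ell^p}\lesssim S_p$.

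The summands of $H_i$ form an admissible family, with a larger constant $a$. So (13) gives
$$\|H_i\|_s\lesssim N^{\frac k2-\frac{k+2}s}\,2^{i/s-i/p}\,b_i,\qquad s\in\{p_0,\infty\}.$$
Let $t_l=2^lN^{-k-2}$ and $c=\min(1/p_0-1/p,\ 1/p)>0$. Then
$$F^*(t_l)\le t_l^{-1/p_0}\sum_{i\le l}\|H_i\|_{p_0}+\sum_{i>l}\|H_i\|_\infty\lesssim N^{k/2}2^{-l/p}\sum_i2^{-c|i-l|}b_i .$$
By Young's inequality on $\mathbb Z$,
$$\|F\|_p^p\le\sum_lt_lF^*(t_l)^p\lesssim N^{kp/2-k-2}S_p^p.\qquad∎$$

## 3. The bilinear estimate for $d\ge4$

### Normalization

From now on, constants depend only on $d$. The substitution $(x,t)\mapsto(\lambda x,\lambda^2t)$ replaces $N_i$ by $\lambda N_i$ and $T$ by $T/\lambda^2$. It reduces Theorems 1 and 2 to $\lambda=1$.

Let $\mu$ be the Plancherel measure on $\mathbb R^m\times\Gamma^*$. It is Lebesgue measure times counting measure, divided by the covolume of $\Gamma$. If $\varphi$ is a majorant of the unit ball in $\mathbb R^n$, then $\hat\varphi$ vanishes on $\Gamma\setminus\{0\}$. Poisson summation gives
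$$\operatorname{covol}(\Gamma)^{-1}\sum_{\gamma\in\Gamma^*}\varphi(\gamma-\xi)=\hat\varphi(0)\qquad\text{for all }\xi\in\mathbb R^n.$$
Hence
$$\mu(B)\lesssim1\quad\text{for every unit ball }B\subset\mathbb R^d. \tag{14}$$

After a fixed linear change of time, the solution with data $f$ is
$$u(x,t)=\int\hat f(\xi)\,e(x\cdot\xi+t|\xi|^2)\,d\mu(\xi).$$
Define $v$ from $g$ in the same way. Estimates on $[0,1]$ hold on every unit interval by time translation. They therefore also hold on $\mathbb R$ with a Schwartz weight in $t$. Let $w(t)$ be a majorant of $[0,1]$.

Put $N=N_2\ge1$, and split $\hat f$ into cubes of diameter $N$. The corresponding products with $v$ have boundedly overlapping spatial Fourier supports. So we may assume
$$\operatorname{supp}\hat f\subset\{|\xi-\eta|\le N\},\qquad\operatorname{supp}\hat g\subset\{|\xi|\le N\}, \tag{15}$$
with $|\eta|\ge N_1$. Define
$$M=M(\eta)=\min\big(N,\ 1+N^2/|\eta|\big),\qquad\vartheta=\eta/|\eta|.$$
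Then $N^{d-3}M\le K$. It suffices to prove, under (15), that
$$\|uv\|^2_{L^2(X\times[0,1])}\lesssim N^{d-3}M\,\|f\|_2^2\|g\|_2^2. \tag{16}$$
We prove this for every $\eta\in\mathbb R^d$. For $\eta=0$, take $M=N$ and any unit vector $\vartheta$.

### Reduction to slabs

Let $u_i$ and $v_i$ be the parts of $u$ and $v$ with frequencies in $\{iM\le\xi\cdot\vartheta<(i+1)M\}$. A point in the space-time Fourier support of $wu_iv_l$ has the form $(\xi+\zeta,\omega)$, where
$$\omega=|\xi|^2+|\zeta|^2+O(1)=2|\eta|\,\xi\cdot\vartheta-|\eta|^2+O(N^2).$$
Together with (15), this shows that $\omega$ determines $\xi\cdot\vartheta$ up to $O(M)$, and hence $i$ up to $O(1)$. The spatial frequency determines $i+l$ up to $O(1)$. Therefore
$$\|wuv\|_2^2\lesssim\sum_{i,l}\|wu_iv_l\|_2^2. \tag{17}$$
Each $u_i$ and each $v_l$ has frequencies in a slab of the form
$$\{\xi:|\xi-\xi_0|\le2N,\ |(\xi-\xi_0)\cdot\vartheta|\le M\}. \tag{18}$$
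By (17) and Hölder's inequality, (16) follows once all data $f$ with Fourier support in such a slab satisfy
$$\|u\|_{L^4(X\times[0,1])}^4\lesssim N^{d-3}M\,\|f\|_2^4. \tag{19}$$

**Proposition 5.** *If $d\ge4$, then (19) holds for every unit vector $\vartheta$ and all $1\le M\le N$.*

*Proof.* Use orthonormal frequency coordinates $(\bar\xi,\xi_d)$ centred at $\xi_0$, with last axis $\vartheta$. Partition the slab into pieces $\sigma$ using a grid of side $M$ in $\bar\xi$. Partition each $\sigma$ into pieces $\kappa$ using a grid of unit cubes. Let $f_\kappa$ and $u_\kappa$ be the corresponding parts of $f$ and $u$.

Lift the solutions to $\mathbb R^{d+1}$. Let $y\in\mathbb R^n$ be the periodic variable, and set
$$U_\kappa=w(t)\,\varphi(y/R)\,u_\kappa,\qquad U_\sigma=\sum_{\kappa\subset\sigma}U_\kappa,\qquad U=\sum_\sigma U_\sigma .$$
For large $R$, the Fourier support of $U_\kappa$ lies in $\{\operatorname{dist}(\xi,\kappa)\le1,\ |\omega-|\xi|^2|\lesssim1\}$. On $\mathbb R^{d+1}$ we may apply a Galilean map and a rotation, so we may assume $\xi_0=0$ and $\vartheta=e_d$.

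Now $|\omega-|\bar\xi|^2|\lesssim M^2$ on the Fourier support of $U$. Freeze $x_d$, rescale parabolically by $M$, and apply Theorem 3 with $k=d-1$ and $p=4$. This is allowed because $4>2+4/(d-1)$. Integrating in $x_d$ and using Minkowski's inequality, we get
$$\|U\|_4\lesssim(N/M)^{(d-3)/4}\Big(\sum_\sigma\|U_\sigma\|_4^2\Big)^{1/2}.$$
Each $\sigma$ has diameter $O(M)$. A Galilean map and Theorem 3 with $k=d$ give
$$\|U_\sigma\|_4\lesssim M^{(d-2)/4}\Big(\sum_{\kappa\subset\sigma}\|U_\kappa\|_4^2\Big)^{1/2}.$$

Combine these inequalities, multiply by $R^{-n/4}$, and let $R\to\infty$. By periodicity, each norm converges to the corresponding norm on $X\times\mathbb R$, times one common positive constant. So
$$\|wu\|_{L^4(X\times\mathbb R)}\lesssim(N^{d-3}M)^{1/4}\Big(\sum_\kappa\|wu_\kappa\|^2_{L^4(X\times\mathbb R)}\Big)^{1/2}.$$
Finally, $\|u_\kappa(t)\|_2=\|f_\kappa\|_2$, and $\|u_\kappa(t)\|_\infty\lesssim\|f_\kappa\|_2$ by (14). Hence $\|wu_\kappa\|_4\lesssim\|f_\kappa\|_2$, and (19) follows. ∎

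This proves (16) for $d\ge4$.

## 4. The bilinear estimate for $d=3$, $m\ge1$

When $m\ge1$, write $X=\mathbb R\times Y$, $\xi=(\xi_1,\xi')$ and $d\mu=d\xi_1\,d\mu'(\xi')$. By (14) applied to $Y$, the $\mu'$-measure of a set is at most a constant times the Lebesgue measure of its $1$-neighbourhood.

Put $\Phi_\rho(\zeta)=|\zeta|^2+|\rho-\zeta|^2$. For $T\ge1$, the space-time Fourier transform of $w(t/T)uv$ is bounded by a constant times
$$H(\rho,\omega)=T\int_{|\Phi_\rho(\zeta)-\omega|\le1/T}|\hat f(\rho-\zeta)\,\hat g(\zeta)|\,d\mu(\zeta). \tag{20}$$
Let $Z(\rho,\omega)$ be the set of $\zeta\in\operatorname{supp}\hat g$ with $\rho-\zeta\in\operatorname{supp}\hat f$ and $|\Phi_\rho(\zeta)-\omega|\le1/T$. Cauchy–Schwarz gives
$$\|uv\|^2_{L^2(X\times[0,T])}\lesssim T\sup_{\rho,\omega}\mu(Z(\rho,\omega))\,\|f\|_2^2\|g\|_2^2. \tag{21}$$

**Lemma 6.** *Let $d\ge3$ and $m\ge1$. If (15) holds and $|\eta_1|\ge10N$, then (16) holds on $[0,T]$, uniformly in $T\ge1$.*

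*Proof.* We may assume $|\rho-\eta|\le2N$. For $|\zeta_1|\le N$,
$$|\partial_{\zeta_1}\Phi_\rho|=|4\zeta_1-2\rho_1|\ge|\eta_1|.$$
So each $\zeta_1$-section of $Z(\rho,\omega)$ has length $\lesssim1/(T|\eta_1|)$.

Also $\Phi_\rho(\zeta)=|\rho|^2-2\eta'\cdot\zeta'+O(N|\eta_1|)$ for $|\zeta|\le N$. Hence $\zeta'$ lies in a box with $d-2$ sides of length $O(N)$ and one side of length
$$\lesssim\min\big(N,\ N|\eta_1|/|\eta'|\big)\lesssim N|\eta_1|/|\eta| .$$
It follows that
$$T\mu(Z(\rho,\omega))\lesssim\frac{N^{d-2}}{|\eta_1|}\Big(1+\frac{N|\eta_1|}{|\eta|}\Big)\lesssim N^{d-3}M.$$
Now apply (21). ∎

**Lemma 7.** *Let $d=3$ and $m\ge1$. If $\hat f$ is supported in $\mathbb R\times\Sigma$, where $\Sigma\subset\mathbb R^2$ is any strip of width $W\ge1$, then $\|u\|^4_{L^4(X\times[0,1])}\lesssim W\|f\|_2^4$.*

*Proof.* Use (21) with $g=f$ and $T=1$. If $\zeta'$ and $\rho'-\zeta'$ lie in $\Sigma$, then so does $\rho'/2$. Write $\zeta-\rho/2=(s,z)\in\mathbb R\times\mathbb R^2$, with $z_2$ the coordinate normal to $\Sigma$. Then $|z_2|\le W$ and $\Phi_\rho(\zeta)=2s^2+2|z|^2+|\rho|^2/2$.

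It therefore suffices to show, uniformly in $\tau$, that the set
$$\{(s,z):|s^2+|z|^2-\tau|\le1,\ |z_2|\le W\}$$
has measure $O(W)$. This is clear if $\tau\le0$. Otherwise put $R=\sqrt{\tau+1}$. The $s$-section is empty for $|z|>R$, and has length $\lesssim(1+R^2-|z|^2)^{-1/2}$ for $|z|\le R$. So the measure is
$$\lesssim\sum_{\substack{1\le D\le2R\\ D\text{ dyadic}}}D^{-1}\mu'(\Omega_D),\qquad\Omega_D=\{0\le R^2-|z|^2\le D^2,\ |z_2|\le W\}.$$

The $1$-neighbourhood of $\Omega_D$ lies in $\{||z|-R|\le1+D^2/R,\ |z_2|\le2W\}$. Every circle centred at $z=0$ meets $\{|z_2|\le2W\}$ in arcs of total length $O(W)$. Polar coordinates give $\mu'(\Omega_D)\lesssim W(1+D^2/R)$. The sum is therefore
$$\lesssim W\sum_D\Big(\frac1D+\frac DR\Big)\lesssim W.\qquad∎$$

*Proof of (16) for $d=3$, $m\ge1$.* By Lemma 6 we may assume $|\eta_1|<10N$. Then $N|\vartheta_1|\le10M$, so on a slab (18) we have $|(\xi'-\xi_0')\cdot\vartheta'|\le21M$.

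If $|\vartheta'|\ge1/2$, the slab therefore lies in $\mathbb R\times\Sigma$ for a strip $\Sigma$ of width $O(M)$. If $|\vartheta'|<1/2$, then $|\vartheta_1|>1/2$ and $N\le20M$, so the same conclusion holds. Lemma 7 gives (19), and hence (16). ∎

The upper bound in Theorem 1 is now proved.

## 5. Long times

Let $m=1$, $n\ge4$ and $T\ge1$. For the upper bound in Theorem 2 it suffices to show, under (15), that
$$\|uv\|^2_{L^2(X\times[0,T])}\lesssim(N+T^{1/2})\,N^{d-4}M\,\|f\|_2^2\|g\|_2^2. \tag{22}$$
By Lemma 6 we may assume $|\eta_1|<10N$. Then $M(\eta')\lesssim M(\eta)$. Indeed, either $|\eta|\ge20N$ and $|\eta'|\ge|\eta|/2$, or $M(\eta)\ge N/20$.

Set $a(\xi')=\|\hat f(\cdot,\xi')\|_{L^2(\mathbb R)}$ and $b(\zeta')=\|\hat g(\cdot,\zeta')\|_{L^2(\mathbb R)}$. For $l\in\mathbb Z$ let
$$Z_l(\rho')=\{\zeta':l\le|\zeta'|^2+|\rho'-\zeta'|^2<l+1\},\qquad c_l(\rho')=\int_{Z_l(\rho')}a(\rho'-\zeta')\,b(\zeta')\,d\mu'(\zeta').$$

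Let $U,V$ be the solutions on $Y$ with Fourier data $a,b$. Take a Schwartz function $\psi(t)$ with $\hat\psi\ge1_{[-1,1]}$. Then $\widehat{\psi UV}(\rho',\omega)\ge c_l(\rho')$ for $l\le\omega<l+1$. Applying (16) on $Y$, which has dimension $n=d-1\ge4$, gives
$$\sum_l\int c_l^2\,d\mu'\lesssim N^{d-4}M\,\|f\|_2^2\|g\|_2^2. \tag{23}$$

We now estimate the function $H$ in (20), which vanishes unless $|\rho_1|\le12N$. Define
$$\delta_l(\rho,\omega)=\sup_{\zeta'\in Z_l(\rho')}\big|\{\zeta_1\in[-N,N]:|\Phi_\rho(\zeta)-\omega|\le1/T\}\big| .$$
With $s=\zeta_1-\rho_1/2$, so that $|s|\le7N$, the condition reads $|2s^2-y|\le1/T$, where
$$y=\omega-\rho_1^2/2-|\zeta'|^2-|\rho'-\zeta'|^2 .$$
The set of such $s$ has length $\lesssim\min(T^{-1/2},T^{-1}|y|^{-1/2})$, and it is empty unless $|y|\lesssim N^2$. As $l$ varies, $y$ ranges over disjoint unit intervals. Hence
$$T\sum_l\delta_l(\rho,\omega)\lesssim T^{1/2}+N .$$

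Define $J\ge0$ by
$$J(\rho,\omega,\zeta')^2=T\int_{|\Phi_\rho(\zeta)-\omega|\le1/T}|\hat f(\rho-\zeta)\,\hat g(\zeta)|^2\,d\zeta_1 .$$
Cauchy–Schwarz, first in $\zeta_1$ and then in $l$, yields
$$H^2\le\Big(\sum_l(T\delta_l)^{1/2}\int_{Z_l}J\,d\mu'\Big)^2\lesssim(T^{1/2}+N)\sum_l\Big(\int_{Z_l}J\,d\mu'\Big)^2.$$
Since $\|J\|_{L^2(d\rho_1d\omega)}=\sqrt2\,a(\rho'-\zeta')\,b(\zeta')$, Minkowski's inequality gives
$$\iint H^2\,d\rho_1\,d\omega\lesssim(T^{1/2}+N)\sum_lc_l(\rho')^2.$$
Integrating in $\rho'$ and using (23) proves (22). ∎

## 6. Lower bounds

Take $\Gamma=\mathbb Z^n$ with $n\ge1$, and $N_1\ge N_2=N\ge1$. Put $I=[0,N/\sqrt d]$. In each example we set $\hat f=\hat g(\cdot-\lceil N_1\rceil e_d)$ and bound from below the ratio
$$\mathcal R=\frac{\|uv\|_2^2}{\|f\|_2^2\|g\|_2^2}.$$
Translating both Fourier supports by $\lceil N\rceil e_d$ leaves $\mathcal R$ unchanged, so the examples also apply to dyadic annuli. Examples (a) and (b) are essentially those of [5, 4].

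**(a)** Let $\hat g=1_{I^d}$. Then $\|g\|_2^2\sim N^d$, and $|u|,|v|\gtrsim N^d$ for $|x|\le c/N$ and $|t|\le c/(NN_1)$. Hence $\mathcal R\gtrsim N^{d-1}/N_1$.

**(b)** Let $\hat g=1_{I^{d-1}\times\{0\}}$. Then $\|g\|_2^2\sim N^{d-1}$, and $|u|=|v|\gtrsim N^{d-1}$ for $|x_1|,\dots,|x_{d-1}|\le c/N$, $|t|\le c/N^2$ and all $x_d$. Hence $\mathcal R\gtrsim N^{d-3}$. Together with (a), this shows that $K$ is optimal.

**(c)** On $\mathbb T^3$, use example (b) with $N$ large. Then $\|uv\|^2_{L^2(\mathbb T^3\times[0,1])}$ counts the triples $(\xi,h,h')$ with $h\cdot h'=0$ and
$$\xi,\ \xi+h,\ \xi+h',\ \xi+h+h'\in I^2\cap\mathbb Z^2 .$$
This is the classical count of rectangles; see [9]. Take $\xi$ in the middle third of the square, $h=ip$ and $h'=jp^\perp$, with $p\in\mathbb Z^2$ primitive and $1\le i,j\le cN/|p|$. The count is
$$\gtrsim N^2\sum_{\substack{|p|\le cN\\ p\text{ primitive}}}\frac{N^2}{|p|^2}\gtrsim N^4\log N .$$
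So $\mathcal R\gtrsim\log N$, whereas $K\le2$ when $N_1\ge N^2$. This completes the proof of Theorem 1.

**(d)** Let $m=1$ and $T\ge1$. Take $g=g_1\otimes g_0$, where $\hat g_1=1_{[0,cT^{-1/2}]}$ and $g_0$ is the better of (a) and (b) on $\mathbb T^n$, with the same interval $I$. The one-dimensional solution satisfies $\|v_1(t)\|_{L^4(\mathbb R)}^4\gtrsim T^{-1/2}\|g_1\|_2^4$ for $|t|\le T$. The flow on $\mathbb T^n$ has period $1$ in time, so on $[0,T]$,
$$\mathcal R\gtrsim T^{1/2}\Big(N^{n-3}+\frac{N^{n-1}}{N_1}\Big)=\frac{T^{1/2}}N\,K .$$
Together with (a) and (b), this completes the proof of Theorem 2. ∎
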